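\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym,enumerate}

\title{Resolvent bounds and asymptotic completeness\\ for Bernoulli surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\LM}{{\mathbb L}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\TM}{{\mathbb T}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Uu}{{\cal U}}
\newcommand{\EE}{{\bf E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Ran}{\mathrm{Ran}\,}
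\newcommand{\dist}{\mathrm{dist}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\IM}{\Im m\,}
\newcommand{\RE}{\Re e\,}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
The discrete Laplacian is perturbed by a bounded random potential supported on a lattice subspace or on the boundary of a half-space. We prove a weighted bound for the resolvent on the surface, up to the real axis and uniform on compact sets of interior energies of the free band. It holds in every dimension and codimension, at every coupling, and for every non-degenerate distribution, Bernoulli included. Almost surely there is no guided wave at any of these energies and the spectrum there is purely absolutely continuous. For stationary potentials the wave operators are complete. The proof replaces spectral averaging by a count of the possible supports of approximate guided waves.
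\\
\\
MSC 2020: 81U99, 47A40, 82B44 \hspace{.6cm} Keywords: surface states, Bernoulli potential
\end{abstract}

\section{Main results and discussion}
\label{sec-intro}

Consider the lattice $\ZM^d\times\LM$ with $d\geq 1$. Here $\LM$ is either $\ZM^{d_\perp}$ with $d_\perp\geq 1$, or the half-line $\{0,1,\ldots\}$, in which case we put $d_\perp=1$. The adjacency operator $H_0$ of this lattice has spectrum $[E_-,E_+]$ with $E_\pm=\pm 2(d+d_\perp)$. Let $\Pi$ denote restriction to the surface $\Lambda=\ZM^d\times\{0\}$, and set
$$
H\;=\;H_0+\Pi^*V\,\Pi\;,\qquad G(z)\;=\;\Pi\,(z-H)^{-1}\,\Pi^*\;,
$$
where $V$ is a real random potential on $\ZM^d$ with $|V(n)|\leq K$. Our only other assumption is that no value of $V$ can be predicted from the others: there are $\delta>0$ and $0<q<1$ such that for each $n$, almost surely,
\begin{equation}
\label{eq-hyp}
\sup_{x\in\RM}\;\PM\bigl(\,|V(n)-x|\leq\delta\;\big|\;V(n'),\,n'\neq n\,\bigr)\;\leq\;q\;.
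\end{equation}
Every bounded i.i.d.\ potential that is not almost surely constant satisfies \eqref{eq-hyp}. So does the sum of such a potential, however weak, and any bounded deterministic one. So do the spins of the Ising model at any positive temperature.

\begin{theo}
\label{theo-res}
Assume \eqref{eq-hyp} and let $J\subset(E_-,E_+)$ be a compact interval. There is a random weight $\Theta:\ZM^d\to[1,\infty)$, depending covariantly on $V$, such that almost surely
\begin{equation}
\label{eq-main}
\bigl\|\,\Theta^{-1}\,G(z)\,\Theta^{-1}\bigr\|\;\leq\;1
\qquad\mbox{for all $z$ with }\;\RE z\in J,\;\;\IM z\neq 0\;.
\end{equation}
It satisfies $\PM(\Theta(n)>t)\leq C\,t^{-a}$ for all $n$ and $t$, where $a=c\log(1/q)$ and $c>0$ depends only on $H_0$ and $J$. In particular, the spectrum of $H$ in $(E_-,E_+)$ is almost surely purely absolutely continuous.
\end{theo}

By the Borel-Cantelli lemma, \eqref{eq-main} implies a limiting absorption bound of the usual kind, with weights $(1+|n|)^{-\sigma}$ for any $\sigma>d/a$ and a random constant.

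The second result concerns the wave operators $W_\pm=\mbox{s-}\lim_{t\to\pm\infty}e^{\imath tH}e^{-\imath tH_0}$, which exist for every $V$ \cite{JL1,CS}. Put $\Ee(k)=2\sum_{i=1}^d\cos k_i$ and $b=2d_\perp$. A momentum $k\in\TM^d$ is an {\em open channel} at energy $E$ if $|E-\Ee(k)|<b$, and a {\em closed channel} if $|E-\Ee(k)|>b$. A {\em guided wave} is a polynomially bounded solution of $H\psi=E\psi$ that is not identically zero on $\Lambda$ and does not radiate. The latter means that for each $x\in\LM$ the Fourier transform of $\psi(\,\cdot\,,x)$ vanishes on the open channels.

\begin{theo}
\label{theo-compl}
Assume \eqref{eq-hyp}. Then the following holds almost surely.
\begin{enumerate}[\rm (i)]
\item There is no guided wave at any energy $E\in(E_-,E_+)$.
\item $\Ran W_++\Ran W_-$ is dense in $\Ran\one_{(E_-,E_+)}(H)$.
\item If the law of $V$ is translation invariant, then $W_+W_+^*=W_-W_-^*=\one_{(E_-,E_+)}(H)$.
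\end{enumerate}
\end{theo}

The bound \eqref{eq-main} also limits the time that a particle can spend on the surface. Let $\Tt$ denote the trace per unit volume along $\Lambda$.

\begin{coro}
\label{coro-time}
Under the hypotheses of Theorem~\ref{theo-res}, almost surely and for all $\psi$,
$$
\int_\RM dt\;\bigl\|\Theta^{-1}\,\Pi\,e^{-\imath tH}\one_J(H)\,\psi\bigr\|^2\;\leq\;2\,\|\psi\|^2\;.
$$
If $V$ is i.i.d.\ and its law has no atoms, then $\Tt(|G(z)|^\sigma)$ is bounded on $\{\RE z\in J,\;\IM z\neq 0\}$ for every $1\leq\sigma<\infty$.
\end{coro}

Whether a disordered surface can carry states at energies where the bulk also propagates is a basic question of the program started by Jak\v{s}i\'c, Molchanov and Pastur \cite{JMP}. For the half-space, Jak\v{s}i\'c and Last \cite{JL1} proved that the spectrum in the band is purely absolutely continuous when the $V(n)$ are independent and have densities. Their argument rests on spectral averaging, which is unavailable for laws with atoms. In \cite{JL2} they excluded surface states in the band for the half-plane at small or large disorder. Completeness is also known for the solvable surface Maryland model \cite{JM,BBP}. For general potentials, the states that do not scatter have been described geometrically \cite{DS,JL2,BM}, but these descriptions do not decide whether such states occur. To our knowledge, even the absence of embedded eigenvalues for a Bernoulli surface was open outside perturbative regimes, and already for $d=1$.

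\vspace{.2cm}

Our starting point was the work of Schulz-Baldes \cite{SB}, which equates the density of the surface projection $\one-W_\pm W_\pm^*$ with a total time delay. It assumes $d_\perp\geq 3$ and small $\|V\|$, so that the $T$-matrix $V+VG(z)V$ stays bounded up to the real axis, and it names this boundedness as the obstacle at strong coupling. Boundedness does fail in general (Section~\ref{sec-flat}), and Theorem~\ref{theo-res} is what replaces it. Theorem~\ref{theo-compl} identifies the surface projection as the spectral projection of $H$ on the complement of the open band.

\vspace{.2cm}

Bernoulli potentials have been mastered in the theory of localization near a spectral edge, by Bourgain and Kenig \cite{BK} in the continuum and in \cite{DSm,LZ,LLZ} on the lattice. Those proofs combine unique continuation with a multiscale analysis that starts from the edge. Inside the band there is no such starting point, and the effective operator on the surface has long range. We keep the idea of free sites from \cite{BK} and otherwise argue at a single scale.

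Suppose that an approximate guided wave is appreciable at $s$ sites of the surface. At each of them it determines the value of $V$, which should cost a factor $q$. The difficulty is that the wave depends on $V$, and that its support may be a very sparse set at an unknown position. We show that, once $V$ is fixed outside a sublattice, all such waves lie close to one of $e^{o(s)}$ linear spaces of dimension $o(s)$. The dimension bound uses Thomas's complex quasi-momentum \cite{Tho} together with subharmonicity of determinants, in the spirit of \cite{CrS}. The count uses an interpolation estimate of Tur\'an type \cite{Naz} and a container argument \cite{BMS,ST} based on the sampling lemma of \cite{GW,CLM}. The last step is a robust form of Odlyzko's lemma \cite{Odl}. All of these ingredients are proved below in the form needed. The one substantial result quoted without proof is the Kato-Rosenblum theorem of \cite{LSSW}, and it is used only for Theorem~\ref{theo-compl}(iii).

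\vspace{.2cm}

Some questions remain. Nothing is claimed at $E_\pm$ or outside the band. The general dispersion relations of \cite{SB} are not covered, because Section~\ref{sec-dim} uses the form of $\Ee$. For laws with atoms we do not know whether the power law in Theorem~\ref{theo-res} can be improved.

\section{The flat surface as an example}
\label{sec-flat}

This section fixes notation and shows what the theorems have to overcome. We write $\hat u(k)=\sum_n u(n)e^{\imath k\cdot n}$, give $\TM^d$ total measure one, and identify a function of $k$ with the convolution operator that it defines. Also $|n|=\max_i|n_i|$ and $Q_R=\{n\in\ZM^d\,:\,|n|\leq R\}$.

Let $h$ be the adjacency operator of $\LM$. Its spectrum is $[-b,b]$, and $H_0$ has fibers $\Ee(k)+h$. Put
$$
g(w)\;=\;\langle 0|(w-h)^{-1}|0\rangle\;,\qquad m(w)\;=\;\frac{1}{g(w)}\;,\qquad M(z)\;=\;m(z-\Ee)\;.
$$
Then $\Pi(z-H_0)^{-1}\Pi^*=M(z)^{-1}$, and the resolvent identity gives
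\begin{equation}
\label{eq-G}
G(z)\;=\;(M(z)-V)^{-1}\;.
\end{equation}

Take $\LM=\ZM$, so that $m(w)=\sqrt{w^2-4}$, and let $V$ be a constant $v>0$. For each $k$ there is a guided wave at energy $E=\Ee(k)+\sqrt{v^2+4}$. When $v$ is not too large, this surface band overlaps $(E_-,E_+)$. Hence \eqref{eq-hyp} cannot be dropped.

Next let $V$ be i.i.d.\ with $v$ in the support of its law. Almost surely there are arbitrarily large boxes on which $V$ is arbitrarily close to $v$. For $E$ in the surface band, wave packets in these boxes give unit vectors $u$ with $\|(M(E)-V)u\|$ arbitrarily small. Thus $\|G(E+\imath\epsilon)\|\to\infty$ as $\epsilon\downarrow 0$, and the weight $\Theta$ cannot be bounded.

Finally, guided waves can be very thin. For $d=2$, the Fourier transform of $u(n)=(-1)^{n_1}\delta_{n_1,n_2}$ is supported where $\Ee=0$. If $|E|>b$ and $V=m(E)$ on the diagonal, then $u$ is the restriction to $\Lambda$ of a guided wave, whatever $V$ is elsewhere. So we cannot assume that supports have positive density.

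\section{The free operator and its channels}
\label{sec-free}

\subsection{The transverse Green function}

\begin{lemma}
\label{lem-m}
\begin{enumerate}[\rm (i)]
\item The function $m$ is analytic off $[-b,b]$, and $|m(w)-w|\leq b/\dist(w,[-b,b])$. If $\IM w>0$, then $\IM m(w)\geq\IM w$.
\item If $|t|<b$, $\dist(t,2\ZM)\geq\eta$ and $0<\epsilon\leq 1$, then
$$
|m(t+\imath\epsilon)|\;\leq\;C\eta^{-d_\perp}\;,\qquad \IM m(t+\imath\epsilon)\;\geq\;c\,\eta^{d_\perp+2}\;.
$$
\end{enumerate}
\end{lemma}

\proof Let $h'$ be $h$ with the origin removed, and let $\phi=h|0\rangle$. The Schur complement formula reads $m(w)=w-\langle\phi|(w-h')^{-1}|\phi\rangle$. As $\|\phi\|^2\leq b$, this gives (i).

The spectral density $\varrho$ of $h$ at the origin is the semicircle density or a $d_\perp$-fold convolution of arcsine densities. Therefore $\varrho(t)\geq c\,(b-|t|)^{d_\perp}$ on $(-b,b)$, and $|\IM g(t+\imath\epsilon)|\geq c\,\eta^{d_\perp}$. Moreover $|g(t+\imath\epsilon)|\leq C/\eta$. This is explicit for $d_\perp=1$. For $d_\perp=2$, $g$ is an elliptic integral with only logarithmic singularities at $0$ and $\pm 4$. For $d_\perp\geq 3$, $g$ is bounded because $\langle 0|e^{\imath th}|0\rangle=O(|t|^{-d_\perp/2})$. Now (ii) follows from $\IM m=|\IM g|/|g|^2$. \qed

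\subsection{Smooth cutoffs}

Fix the interval $J$ and a number $p\geq 1$. Unless stated otherwise, constants $C,c>0$ depend only on $H_0,J,K,p$. For real $E$ define
\begin{align*}
\Oo(E,\eta)&\;=\;\{k\,:\,|E-\Ee(k)|<b\,,\;\;\dist(E-\Ee(k),2\ZM)>\eta\}\;,\\
\Cc(E,\eta)&\;=\;\{k\,:\,|E-\Ee(k)|>b+\eta\}\;.
\end{align*}
Integrating over $k_1$ first, one sees that the complement of their union has measure at most $C\sqrt\eta$. By compactness there are $\eta_0>0$ and an integer $\nu\geq 4$, depending only on $H_0$ and $J$, such that for all $E$ in a neighborhood of $J$
\begin{equation}
\label{eq-cube}
\Oo(E,\eta_0)\;\mbox{ contains a closed cube of side }2\beta\;,\qquad\beta=\pi/\nu\;.
\end{equation}

The large parameter of the proof is an integer $T$. All statements are meant for $T\geq T_0$, where $T_0$ may also depend on $q$ and $\delta$. Set
$$
\gamma\;=\;(\log T)^{-1/8}\;,\qquad\eta\;=\;\gamma^4\;,\qquad\ell\;=\;T^3\;.
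$$
To $E\in J$ we associate the largest point $E_0\leq E$ of the grid $e^{-\gamma T}\ZM$. Let $\chi_o$ and $\chi_c$ be the indicator functions of $\Oo(E_0,5\eta/2)$ and $\Cc(E_0,5\eta/2)$, convolved with a non-negative mollifier of Gevrey order $2$ and radius $\eta/(8d)$. Then $\chi_o=1$ on $\Oo(E_0,3\eta)$ and $\chi_o$ is supported in $\Oo(E_0,2\eta)$. The same holds for $\chi_c$ and $\Cc$. For complex $E$ with $|E-E_0|\leq\eta$ put
$$
m_E\;=\;\chi_c\;m(E-\Ee)\;.
$$
By Lemma~\ref{lem-m}(i) and Cauchy's estimates, the $j$th derivatives of $\chi_o,\chi_c,m_E$ in any coordinate are bounded by $(C/\eta)^{j+1}(j!)^2$. Their Fourier coefficients are therefore $O(\eta^{-1}e^{-c\sqrt{\eta|n|}})$. So each of the three convolution kernels $f$ satisfies
\begin{equation}
\label{eq-kernel}
\sum_n|f(n)|\,(1+|n|)^p\;\leq\;T\;,\qquad\sum_{|n|\geq\ell}|f(n)|\,(1+T^4+|n|)^p\;\leq\;e^{-2T}\;.
\end{equation}

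\subsection{Quasi-modes}

The residual of a polynomially bounded $u:\ZM^d\to\CM$ at energy $E\in J$ is the $\CM^3$-valued sequence
$$
\Rr_{E,T}\,u\;=\;\bigl(\,\chi_o u\,,\;\chi_oVu\,,\;\chi_cVu-m_Eu\,\bigr)\;.
$$

\begin{defini}
A $T$-quasi-mode of energy $E\in J$ is a sequence $u$ with $|u(0)|=1$, with $|u(n)|\leq(1+|n|)^p$ for all $n$, and with $|\Rr_{E,T}u(n)|\leq e^{-T}$ for $n\in Q_{T^4}$.
\end{defini}

\begin{lemma}
\label{lem-residual}
\begin{enumerate}[\rm (i)]
\item If $\psi$ is a guided wave of energy $E\in J$, then $\Rr_{E,T}\Pi\psi=0$.
\item If $u\in\ell^2(\ZM^d)$ and $z=E+\imath\epsilon$ with $E\in J$ and $0<\epsilon\leq 1$, then $\|\Rr_{E,T}u\|\leq T\,r_z(u)$, where
$$
r_z(u)\;=\;\|(M(z)-V)u\|+\langle u|\,\IM M(z)\,|u\rangle^{1/2}\;.
$$
\end{enumerate}
\end{lemma}

\proof (i) Let $u=\Pi\psi$. The eigenvalue equation reads $(E-\Ee-h)\hat\psi=\widehat{Vu}\,|0\rangle$. On open channels $\hat\psi=0$, so $\hat u=\widehat{Vu}=0$ there. On closed channels the kernel of $(E-\Ee(k)-h)^{-1}$ is smooth in $k$ and decays exponentially. Hence $\hat u=g(E-\Ee)\widehat{Vu}$ there.

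(ii) The support of $\chi_o$ lies in $\Oo(E,\eta)$. Lemma~\ref{lem-m}(ii) thus gives $\|\chi_ou\|\leq\eta^{-C}r_z(u)$, and then $\|\chi_oVu\|\leq r_z(u)+\|\chi_oM(z)u\|\leq\eta^{-C}r_z(u)$. On the support of $\chi_c$ we have $|m(z-\Ee)-m(E-\Ee)|\leq C\eta^{-2}\epsilon$. Since $\epsilon\|u\|^2\leq r_z(u)^2$, the third component is at most $C\eta^{-2}r_z(u)$. \qed

\section{Deterministic analysis of quasi-modes}
\label{sec-det}

In this section $V$ is any real potential with $|V|\leq K$.

\subsection{Truncation}
\label{sec-trunc}

Let $u$ be a $T$-quasi-mode. For integers $j\leq\sqrt T$ put $U_j=\{n\in Q_{2j\ell}\,:\,|u(n)|\geq e^{-j\sqrt T}\}$. These sets increase with $j$, contain $0$, and lie in $Q_{T^4}$. Since $(1+T^{-1/3})^{\sqrt T/3}>|Q_{T^4}|$, there is a $j$ with $\sqrt T/2\leq j\leq\sqrt T-1$ and $|U_{j+1}|\leq(1+T^{-1/3})|U_j|$. Fix such a $j$ and write
$$
U=U_j\;,\qquad X=U_{j+1}\setminus U_j\;,\qquad s=|U|\;,\qquad R=2j\ell\;,\qquad\lambda=e^{-j\sqrt T}\;.
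$$
We call $U$ the support of $u$. Then $|X|\leq T^{-1/3}s$, $\;\lambda\leq e^{-T/2}$, $\;e^{-T}\leq\lambda e^{-\sqrt T}$, and
\begin{equation}
\label{eq-trunc}
|u|\geq\lambda\;\mbox{ on }U\subset Q_R\;,\qquad|u|<\lambda e^{-\sqrt T}\;\mbox{ on }Q_{R+2\ell}\setminus(U\cup X)\;.
\end{equation}

\subsection{Size and shape of the support}

A bounded sequence has bandwidth $\beta'$ if its Fourier transform is supported in $[-\beta',\beta']^d$. Bandwidths add under multiplication.

\begin{lemma}
\label{lem-test}
Let $x\in U$. Suppose that $\varphi$ has bandwidth $\beta/2$, that $\varphi(x)=1$, and that $\varphi$ vanishes on $(U\cup X)\setminus\{x\}$. Then $|u(x)|\leq C\,\|\varphi\|_\infty\,\lambda e^{-\sqrt T}$.
\end{lemma}

\proof Fix $\kappa$ of bandwidth $\beta/2$ with $\kappa(0)=1$ and $|\kappa(n)|\leq Ce^{-\sqrt{|n|}}$. Let $k_0$ be the center of the cube \eqref{eq-cube} for $E_0$, and put $f(n)=e^{\imath k_0\cdot n}\kappa(n-x)\varphi(n)$. Since $\chi_o=1$ on that cube,
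$$
\sum_nf(n)\,u(n)\;=\;\sum_nf(n)\,(\chi_ou)(n)\;.
$$
On both sides, the terms with $n\notin Q_{R+2\ell}$ add up to at most $\|\varphi\|_\infty e^{-T}$, by the decay of $\kappa$ and \eqref{eq-kernel}. On $Q_{R+2\ell}$ we have $|\chi_ou|\leq e^{-T}$. By \eqref{eq-trunc}, the remaining terms on the left add up to $e^{\imath k_0\cdot x}u(x)+O(\|\varphi\|_\infty\lambda e^{-\sqrt T})$. \qed

\begin{lemma}
\label{lem-turan}
Let $Y\subset\ZM^d\setminus\{x\}$ have at most $N$ points. There is $\varphi$ of bandwidth $\beta/4$ with $\varphi(x)=1$, $\varphi|_Y=0$ and $\|\varphi\|_\infty\leq(16e/\beta)^{dN}$.
\end{lemma}

\proof Let $x=0$. Each point of $Y$ has a non-zero coordinate. By taking a product over coordinates we may therefore assume $d=1$. Put
$$
\varphi(n)\;=\;\prod_{y\in Y}\frac{\sin(\theta_y(y-n))}{\sin(\theta_yy)}\;,\qquad\theta_y\;=\;\min\Bigl\{\frac{\beta}{4N}\,,\,\frac{1}{|y|}\Bigr\}\;.
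$$
The bandwidth is $\sum_y\theta_y\leq\beta/4$. Order $Y$ by modulus. The $i$th point has $|y|\geq i/2$, so its denominator has modulus at least $\theta_y|y|/2\geq\beta i/(16N)$. Finally $\prod_{i\leq N}16N/(\beta i)\leq(16e/\beta)^N$. \qed

\begin{proposi}
\label{prop-support}
\begin{enumerate}[\rm (i)]
\item $s\geq c_1T$, where $c_1>0$ depends only on $d$ and $\nu$.
\item With $r=\lceil\log^4T\rceil$, there is $P\subset U$ such that $|P|\leq s/\log^2T$ and $U\subset P+Q_r$.
\end{enumerate}
\end{proposi}

\proof (i) Apply the two lemmas at $x=0$ with $N=2s$. This gives $1\leq C(16e/\beta)^{2ds}e^{-T/2}$.

(ii) Let $P$ be a maximal subset of $U$ with mutual distances greater than $r$. Then $U\subset P+Q_r$. Suppose that $|P|>s/\log^2T$.

Take a Schwartz function $\phi$ on $\RM^d$ with $\phi(0)=1$ and Fourier support in $[-1,1]^d$. For $x\in P$ set $\phi_x(n)=\phi(C_0(n-x)/r)$. For a large constant $C_0$, the matrix $(\phi_x(x'))_{x,x'\in P}$ differs from the identity by at most $\frac12$ as an operator on $\ell^\infty(P)$. Also $\sum_x|\phi_x|\leq C$. Hence there is a linear map $\alpha\in\CM^P\mapsto\varphi_\alpha$ such that $\varphi_\alpha$ has bandwidth $C_0/r$, $\;\varphi_\alpha|_P=\alpha$, and $\|\varphi_\alpha\|_\infty\leq C\|\alpha\|_\infty$.

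For $Y\subset U\cup X$, let $\pi_Y$ be the orthogonal projection in $\ell^2(P)$ onto $\{\alpha\,:\,\varphi_\alpha|_Y=0\}$. Say that $Y$ {\em screens} $x\in P$ if $\langle x|\pi_Y|x\rangle<\frac12$. Since $\one-\pi_Y$ has rank at most $|Y|$, the set $Y$ screens at most $2|Y|$ points. If $Y$ does not screen $x$, then $\alpha=\pi_Y|x\rangle/\langle x|\pi_Y|x\rangle$ has norm at most $\sqrt2$, and
\begin{equation}
\label{eq-unscreened}
\varphi_\alpha(x)=1\;,\qquad\varphi_\alpha|_Y=0\;,\qquad\|\varphi_\alpha\|_\infty\leq C\;.
\end{equation}

Bisect $U\cup X$ repeatedly until only single points are left. The resulting binary tree of subsets has depth at most $C\log T$, so the sizes of its nodes add up to at most $Cs\log T$. Hence some $x\in P$ is screened by at most $N=\lceil C\log^3T\rceil$ nodes.

Consider the nodes that do not screen $x$ and are either the root or a child of a node that does. There are at most $2N+1$ of them. They cover $U\cup X$, except for at most $N$ points whose leaves screen $x$. Multiply the functions \eqref{eq-unscreened} of these nodes with the function of Lemma~\ref{lem-turan} for the uncovered points other than $x$. The product $\varphi$ has bandwidth $(2N+1)C_0/r+\beta/4\leq\beta/2$, and $\|\varphi\|_\infty\leq e^{C\log^3T}$. Lemma~\ref{lem-test} now gives $|u(x)|<\lambda$, which contradicts \eqref{eq-trunc}. \qed

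\subsection{A dimension bound}
\label{sec-dim}

Let $B$ be a coset of $(\nu\ZM)^d$ in $\ZM^d$. Its points will be the free sites. For pairs of sequences $w=(u,v)$ define
$$
A_Ew\;=\;\bigl(\,\one_{B^c}(v-Vu)\,,\;\chi_ou\,,\;\chi_ov\,,\;\chi_cv-m_Eu\,\bigr)\;.
$$
This operator does not depend on $V|_B$, and $A_E(u,Vu)=(0,\Rr_{E,T}u)$. Put $\xi=\exp(T^{1/3})$. The next estimate is proportional to the size of the support, however that support is shaped.

\begin{proposi}
\label{prop-dim}
Let $D\subset\ZM^d$ be finite. If $Z\subset\ell^2(D)^2$ is a subspace on which $\|A_{E_0}w\|\leq 2\xi^{-1}\|w\|$, then $\dim Z\leq C\gamma^2|D|$.
\end{proposi}

\proof Put $\Oo'=\Oo(E_0,5\eta)$ and $\Cc'=\{k\in\Cc(E_0,5\eta)\,:\,\dist(k_1,\pi\ZM)>2\eta\}$. The rest $\Nn$ of the torus has measure $|\Nn|\leq C\sqrt\eta=C\gamma^2$. The positive operator $\one_D\one_\Nn\one_D$ has trace $|\Nn||D|$. So there is a subspace $\Ss\subset\ell^2(D)^2$ of codimension at most $4|\Nn||D|$ on which $\|\one_\Nn u\|\leq\frac12\|u\|$.

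Let $y\geq 1$ be a constant chosen below, and let $e_1$ be the first unit vector. For $\theta=\theta_1+\imath\theta_2$ in the rectangle $|\theta_1|\leq\eta$, $\;0\leq\theta_2\leq y+1$, define on $\Ss$
$$
{\sf A}(\theta)w\;=\;\Bigl(\,\one_{B^c}(v-Vu)\,,\;\one_{\Oo'}u\,,\;\one_{\Oo'}v\,,\;\one_{\Cc'}\bigl(v-m(E_0-\Ee(\,\cdot\,+\theta e_1))\,u\bigr)\Bigr)\;.
$$
For $k\in\Cc'$, the point $E_0-\Ee(k+\theta e_1)$ has distance at least $c\eta^2$ from $[-b,b]$. Indeed, for $\theta_2\leq\eta/2$ it is within $3\eta$ of $E_0-\Ee(k)$. For $\theta_2\geq\eta/2$ its imaginary part $2\sin(k_1+\theta_1)\sinh\theta_2$ has modulus at least $c\eta^2$. So ${\sf A}$ is analytic near the rectangle, with norm at most $C\eta^{-2}$ on it. Let
$$
\Phi(\theta)\;=\;\log\bigl\|\wedge^{\dim\Ss}{\sf A}(\theta)\bigr\|
$$
be the sum of the logarithms of its singular values. This function is subharmonic, and $\Phi\leq C|D|\log(1/\eta)$ on the rectangle.

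{\em Real $\theta$.} The map $w\mapsto w_\theta=e^{\imath\theta n_1}w$ is unitary on $\ell^2(D)^2$ and commutes with $V$ and $\one_{B^c}$. It translates Fourier transforms by $\theta e_1$. Since $\chi_o=1$ on $\Oo'+\theta e_1$ and $\chi_c=1$ on $\Cc'+\theta e_1$, we get $\|{\sf A}(\theta)w_\theta\|\leq\|A_{E_0}w\|$ whenever $w_\theta\in\Ss$. Put $\sigma=\dim Z-4|\Nn||D|$, which we may assume positive. Then ${\sf A}(\theta)$ has at least $\sigma$ singular values not exceeding $2\xi^{-1}$, and so
$$
\Phi(\theta)\;\leq\;C|D|\log(1/\eta)-\sigma T^{1/3}\;,\qquad-\eta\leq\theta\leq\eta\;.
$$

{\em The point $\theta=\imath y$.} If $f$ is supported in $B$, then $|\hat f|$ has period $2\beta$ in each coordinate. By \eqref{eq-cube}, $\|f\|\leq\nu^{d/2}\|\one_{\Oo'}f\|$. Let $w\in\Ss$ and $\alpha=\|{\sf A}(\imath y)w\|$. Then
$$
\|\one_{B^c}v\|\;\leq\;\alpha+K\|u\|\;,\qquad\|\one_Bv\|\;\leq\;\nu^{d/2}\bigl(\alpha+\|\one_{B^c}v\|\bigr)\;.
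$$
Thus $\|v\|\leq C_1(\alpha+\|u\|)$, with $C_1$ independent of $y$. As $|2\cos(k_1+\imath y)|\geq 2\sinh y$, Lemma~\ref{lem-m}(i) lets us fix $y$ such that $|m(E_0-\Ee(k+\imath ye_1))|\geq 4C_1$ for all $k$. Splitting the torus into $\Oo'$, $\Cc'$ and $\Nn$ gives
$$
\|u\|\;\leq\;\alpha+\frac{\alpha+\|v\|}{4C_1}+\frac12\,\|u\|\;.
$$
Hence $\|w\|\leq C\alpha$, and $\Phi(\imath y)\geq-C|D|$.

{\em Comparison.} With $\omega=\pi/(2\eta)$, consider the harmonic function
$$
\cos(\omega\theta_1)\;\frac{\sinh(\omega(y+1-\theta_2))}{\sinh(\omega(y+1))}\;.
$$
It lies in $[0,1]$ on the real side of the rectangle and vanishes on the other three sides. At $\imath y$ it is at least $\frac12e^{-\omega y}$. The maximum principle yields
$$
\sigma\;\leq\;C|D|\,\log(1/\eta)\,e^{\omega y}\,T^{-1/3}\;.
$$
Since $\omega=\frac\pi2\sqrt{\log T}$, the right side is at most $\gamma^2|D|$. \qed

\subsection{Approximation by linear spaces}

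Fix $E_0$, $j$, $X$, $B$ and $V|_{B^c}$. Recall that $j$ determines $R$ and $\lambda$.

\begin{proposi}
\label{prop-linear}
Let $D\subset Q_R\setminus X$ satisfy $|X|\leq T^{-1/3}|D|$. There is a subspace $Z(D)\subset\ell^2(D\cup X)^2$ of dimension at most $C\gamma|D|$ with the following property. Whatever the values $V|_B\in[-K,K]^B$, if $u$ is a $T$-quasi-mode with data $E_0,j,X$ and support $U\subset D$, then $w=\one_{U\cup X}(u,Vu)$ satisfies
\begin{equation}
\label{eq-close}
\dist(w,Z(D))\;\leq\;\lambda e^{-\sqrt T/2}\;.
\end{equation}
\end{proposi}

\proof Let $A'_E$ be the restriction of $\one_{Q_{R+\ell}}A_E$ to $\ell^2(D\cup X)^2$, and let $E$ be the energy of $u$. On $Q_{R+\ell}$ we have $|A_E(u,Vu)|\leq e^{-T}$. The difference $(u,Vu)-w$ is $O(\lambda e^{-\sqrt T})$ on $Q_{R+2\ell}$ and $O((1+|n|)^p)$ outside. By \eqref{eq-kernel},
\begin{equation}
\label{eq-Aw}
\|A'_Ew\|\;\leq\;T^C\lambda e^{-\sqrt T}\;,\qquad\|w\|\;\leq\;T^C\;.
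\end{equation}

Let $\pi$ be the spectral projection of $|A'_{E_0}|$ on $[0,\xi^{-1}]$. A vector $w'$ in its range that vanishes on $X$ is supported in $D\subset Q_R$. By \eqref{eq-kernel} it satisfies $\|A_{E_0}w'\|\leq 2\xi^{-1}\|w'\|$. Proposition~\ref{prop-dim} therefore shows that $\pi$ has rank at most $C\gamma^2|D|+2|X|\leq C\gamma^2|D|$.

The singular value decomposition provides $L$ with $LA'_{E_0}=\one-\pi$ and $\|L\|\leq\xi$. For $|E'-E_0|\leq\xi^{-2}$ we have $\|A'_{E'}-A'_{E_0}\|\leq C\eta^{-2}\xi^{-2}$. In this disc the analytic function
$$
N(E')\;=\;\pi+LA'_{E'}\;=\;\one+L\,(A'_{E'}-A'_{E_0})
$$
thus has an inverse of norm at most $2$. Write $N(E')^{-1}=\sum_{i\geq0}(E'-E_0)^iN_i$, where $\|N_i\|\leq 2\xi^{2i}$, and define
$$
Z(D)\;=\;\sum_{0\leq i\leq 4/\gamma}\Ran(N_i\pi)\;.
$$
This space has dimension at most $C\gamma|D|$ and does not depend on $V|_B$ or $E$. Now
$$
w\;=\;N(E)^{-1}\pi w+N(E)^{-1}LA'_Ew\;.
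$$
By \eqref{eq-Aw}, the second term has norm at most $2\xi T^C\lambda e^{-\sqrt T}$. Since $|E-E_0|\leq e^{-\gamma T}$, the first term is within $4(\xi^2e^{-\gamma T})^{4/\gamma}T^C\leq e^{-3T}$ of $Z(D)$. Together these give \eqref{eq-close}. \qed

\subsection{Containers for the support}

From now on $e^{o(s)}$ denotes a bound $e^{\varepsilon(T)s}$, valid for all $s\geq c_1T$, with $\varepsilon(T)\to0$ as $T\to\infty$. In addition to the previous data, fix $s$ and the set $P$ of Proposition~\ref{prop-support}. Let $\Uu$ be the family of supports of all $T$-quasi-modes with these data, as $V|_B$ ranges over $[-K,K]^B$.

\begin{proposi}
\label{prop-cont}
There are at most $e^{o(s)}$ sets $D\subset Q_R\setminus X$, with $s\leq|D|\leq 2s$, such that each $U\in\Uu$ is contained in one of them.
\end{proposi}

\proof Every $U\in\Uu$ lies in $D_0=((P+Q_r)\cap Q_R)\setminus X$, and $|D_0|\leq Cs\log^{4d}T$. We show how to replace any $D\subset D_0$ that contains a member of $\Uu$ by $e^{o(s)}$ smaller sets. For $Y\subset D$ put
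$$
\fr(Y)\;=\;\bigl\{n\in D\setminus Y\,:\;|z_1(n)|>\|z_1\|_{\ell^2(Y)}\;\mbox{ for some }(z_1,z_2)\in Z(D)\bigr\}\;.
$$
We need two facts. First, if $U\in\Uu$, $U\subset D$ and $Y\subset D\setminus U$, then $U\subset\fr(Y)$. This follows from \eqref{eq-close}, because the first component of $w$ has modulus at least $\lambda$ on $U$ and vanishes on $Y$.

Second, call $n\in Y$ {\em extreme} if $n\in\fr(Y\setminus\{n\})$. In that case the orthogonal projection in $\ell^2(Y)$ onto $\{z_1|_Y:z\in Z(D)\}$ has diagonal entry greater than $\frac12$ at $n$. Hence $Y$ has at most $2\dim Z(D)\leq C\gamma|D|$ extreme points.

Let $\tau=\sqrt\gamma$, and let $F\subset D$ be an auxiliary random set that contains each point independently with probability $\tau$. Fix $U\subset D$ in $\Uu$ and put $Y=F\setminus U$. For $n\in D\setminus U$, the event $n\in\fr(Y\setminus\{n\})$ is independent of the event $n\in F$. Therefore
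$$
\EE\,|\fr(Y)\setminus U|\;=\;\frac{1-\tau}{\tau}\;\EE\,\#\{\mbox{extreme points of }Y\}\;\leq\;C\tau|D|\;.
$$
Also $\EE\,|F\cap U|=\tau s$. By Markov's inequality, with probability at least $\frac12$,
\begin{equation}
\label{eq-serve}
|\fr(F\setminus U)|\;\leq\;s+C\tau|D|\;,\qquad|F\cap U|\;\leq\;4\tau s\;.
\end{equation}
So in any collection of such sets $U$, a single $F$ satisfies \eqref{eq-serve} for at least half of them. As $D$ has $2^{|D|}$ subsets, a list of $|D|+1$ sets $F$ serves all $U$. The set $\fr(F\setminus U)\supset U$ is determined by $F$ and $F\cap U$. The number of sets obtained in this way is therefore at most
$$
(|D|+1)\,\Bigl(\frac{e|D|}{4\tau s}\Bigr)^{4\tau s}\;\leq\;\exp\bigl(C\tau s\log\log T\bigr)\;=\;e^{o(s)}\;.
$$
Apply this step $64d+1$ times, starting from $D_0$. Since $\tau^{64d}=\log^{-4d}T$, the final sets have size at most $s/(1-C\tau)+(C\tau)^{64d+1}|D_0|\leq 2s$. \qed

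\section{Random surface potentials}
\label{sec-random}

\subsection{Quasi-modes are exponentially unlikely}

\begin{proposi}
\label{prop-prob}
Assume \eqref{eq-hyp} and let $c_2=c_1\nu^{-d}/4$. For $T\geq T_0$, the probability that there exists a $T$-quasi-mode with some energy $E\in J$ is at most $q^{c_2T}$.
\end{proposi}

\proof The events below are projections of Borel sets. They are thus universally measurable, and Fubini's theorem applies to them. Hypothesis \eqref{eq-hyp} persists for the remaining variables when one conditions on some values of $V$. By successive conditioning, for any finite set $I$ and any fixed $x_n\in\CM$,
\begin{equation}
\label{eq-product}
\PM\bigl(\,|V(n)-x_n|\leq\delta\;\mbox{ for all }n\in I\,\bigr)\;\leq\;q^{|I|}\;.
\end{equation}

To a quasi-mode attach the data $s,E_0,j,X,P$ of Section~\ref{sec-det}, and a coset $B$ with $|U\cap B|\geq\nu^{-d}s$. Here $s\geq c_1T$. For given $s$, there are at most $Ce^{\gamma T}$ choices of $E_0$, at most $\sqrt T$ of $j$, and $\nu^d$ of $B$. The sets $X$ and $P$ are subsets of $Q_{T^4}$ with at most $s/\log^2T$ points each. Altogether there are $e^{o(s)}$ choices.

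Fix the data and condition on $V|_{B^c}$. This fixes the $e^{o(s)}$ sets $D$ of Proposition~\ref{prop-cont} and the spaces $Z(D)$, which have dimension at most $C\gamma s$. Fix one $D$, and suppose that there is a quasi-mode with these data and with $U\subset D$.

For $n\in D\cap B$ consider the linear functional $f_n(z)=z_2(n)-V(n)z_1(n)$ on $Z(D)$. Among the bases $(f_n)_{n\in S}$ of the span of these functionals, choose one whose determinant has maximal modulus. Then $|S|\leq C\gamma s$, and Cramer's rule gives
\begin{equation}
\label{eq-cramer}
|f_n(z)|\;\leq\;\sum_{n'\in S}|f_{n'}(z)|\qquad\mbox{for all }n\in D\cap B\,,\;z\in Z(D)\;.
\end{equation}
There are $e^{o(s)}$ possible sets $S$. Fix one of them and condition also on $V|_S$. The set
$$
I\;=\;\Bigl\{n\in(D\cap B)\setminus S\,:\;\sum_{n'\in S}|f_{n'}(z)|<\delta\,|z_1(n)|\;\mbox{ for some }z\in Z(D)\Bigr\}
$$
is now deterministic. For each $n\in I$ choose one such $z$ and put $x_n=z_2(n)/z_1(n)$. If \eqref{eq-cramer} holds, then $|V(n)-x_n|<\delta$ for every $n\in I$.

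The existence of the quasi-mode forces $I$ to be large. Indeed, the vector $z\in Z(D)$ closest to $w$ satisfies, by \eqref{eq-close},
$$
\sum_{n'\in S}|f_{n'}(z)|\;\leq\;T^C\lambda e^{-\sqrt T/2}\;<\;\delta\lambda/2\;,\qquad|z_1|\geq\lambda/2\;\mbox{ on }U\;.
$$
Hence $I\supset(U\cap B)\setminus S$, and $|I|\geq\frac12\nu^{-d}s$. By \eqref{eq-product}, the event that such a quasi-mode exists and \eqref{eq-cramer} holds for this $S$ has conditional probability at most $q^{\nu^{-d}s/2}$. Summing over all choices bounds the total probability by
$$
\sum_{s\geq c_1T}e^{o(s)}\,q^{\nu^{-d}s/2}\;\leq\;q^{c_2T}\;.
$$
\qed

\subsection{Construction of the weight}

\noindent{\bf Proof of Theorem~\ref{theo-res}.} Put $a=\frac12c_2\log(1/q)$ and $p=(d+1)(1+1/a)$. Note that $c_2$ does not depend on $p$, $K$ or $\delta$. For $x\in\ZM^d$, let $T_x$ be the least $T\geq T_0$ such that the translated potential $V(x+\,\cdot\,)$ has no $T$-quasi-mode with energy in $J$. Proposition~\ref{prop-prob} gives $\PM(e^{2T_x}>t)\leq Ct^{-a}$. With a constant $C_2\geq 1$ chosen below, define
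$$
\Theta(n)\;=\;C_2\,\sup_x\;(1+|x-n|)^{d+1-p}\,e^{2T_x}\;.
$$
Since $(p-d-1)a=d+1$, a union bound gives $\PM(\Theta(n)>t)\leq Ct^{-a}$.

Let $z=E+\imath\epsilon$ with $E\in J$ and $0<\epsilon\leq1$, and let $0\neq u\in\ell^2(\ZM^d)$. Put
$$
\zeta(x)^2\;=\;\sum_{T\geq T_0}e^{-2T}\sum_{|x'-x|\leq T^4}|\Rr_{E,T}u(x')|^2\;.
$$
By Lemma~\ref{lem-residual}(ii), $\|\zeta\|\leq C\,r_z(u)$. Given $n$, let $x$ maximize $|u(x)|(1+|x-n|)^{-p}$. Then $u(x+\,\cdot\,)/u(x)$ satisfies the normalization and the growth condition of a quasi-mode. It is not a $T_x$-quasi-mode for $V(x+\,\cdot\,)$, so it violates the residual condition. This implies $|u(x)|\leq e^{2T_x}\zeta(x)$. Consequently
$$
|u(n)|\;\leq\;(1+|x-n|)^{-p}\,e^{2T_x}\,\zeta(x)\;\leq\;\frac{\Theta(n)}{C_2}\;\sum_{x'}(1+|x'-n|)^{-d-1}\,\zeta(x')\;.
$$
For $C_2$ large, Young's inequality gives
\begin{equation}
\label{eq-apriori}
\|\Theta^{-1}u\|\;\leq\;\tfrac12\,r_z(u)\;.
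\end{equation}

Now take $u=G(z)\Theta^{-1}f$ with $\|f\|=1$. By \eqref{eq-G}, $(M(z)-V)u=\Theta^{-1}f$, and so
$$
\langle u|\,\IM M(z)\,|u\rangle\;=\;\IM\langle u|\Theta^{-1}f\rangle\;\leq\;\|\Theta^{-1}u\|\;.
$$
By \eqref{eq-apriori}, the number $t=\|\Theta^{-1}u\|$ satisfies $t\leq\frac12(1+\sqrt t)$, whence $t\leq 1$. This proves \eqref{eq-main} for $0<\IM z\leq1$. For $\IM z>1$ the bound is trivial, and for $\IM z<0$ it follows by taking adjoints.

In particular, the spectral measure of each site of $\Lambda$ has a bounded density on $J$. On the orthogonal complement of the cyclic subspace generated by $\ell^2(\Lambda)$, the operator $H$ coincides with $H_0$. So the spectrum in $J$ is purely absolutely continuous. Countably many intervals $J$ exhaust $(E_-,E_+)$. \qed

\noindent{\bf Proof of Corollary~\ref{coro-time}.} By \eqref{eq-main}, the spectral measure of $H$, sandwiched between $\Theta^{-1}\Pi$ and its adjoint, has a density of norm at most $1/\pi$ on $J$. The first claim is then Kato's smoothness estimate \cite{Kat}. For an i.i.d.\ law without atoms, \eqref{eq-hyp} holds with any $q>0$ if $\delta$ is small. We may thus arrange that $a>2\sigma$. Since $G(z)$ is a covariant contraction multiplied on both sides by $\Theta$, H\"older's inequality for the trace gives $\Tt(|G(z)|^\sigma)\leq\EE\,\Theta(0)^{2\sigma}<\infty$. \qed

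\subsection{Completeness of the wave operators}

\noindent{\bf Proof of Theorem~\ref{theo-compl}.} (i) Let $\psi$ be a guided wave of energy $E\in J$, let $u=\Pi\psi$, and choose $x$ with $u(x)\neq0$. For some integer $p$, Lemma~\ref{lem-residual}(i) shows that $u(x+\,\cdot\,)/u(x)$ is a $T$-quasi-mode for $V(x+\,\cdot\,)$ for all large $T$. By Proposition~\ref{prop-prob}, this has probability zero for each $x$, $p$ and $J$. Countably many of these suffice.

\vspace{.2cm}

(ii) We deduce this deterministically from (i). By the intertwining relation, $\Ran W_\pm\subset\Ran\one_{(E_-,E_+)}(H)$. Let $\Hh_s$ be the orthogonal complement of $\Ran W_++\Ran W_-$ in the latter space. It is invariant under bounded functions of $H$. We must show that every $\psi\in\Hh_s$ vanishes.

Let $I\subset\RM$ be an open interval and $O\subset\TM^d$ an open set such that $|E-\Ee(k)|\leq b'<b$ on $I\times O$. Take a real $f\in C_c^\infty(I)$ and $\alpha\in\ell^2(\ZM^d)$ with $\hat\alpha$ vanishing outside $O$. With $\varrho$ as in the proof of Lemma~\ref{lem-m}, put
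$$
\phi\;=\;f(H_0)\,\bigl(\one_{[-b',b']}/\varrho\bigr)(h)\,\Pi^*\alpha\;.
$$
Computing in each fiber, one finds $\Pi e^{-\imath tH_0}\phi=\tilde f(t)\,\alpha$ with $\tilde f(t)=\int dE\,e^{-\imath tE}f(E)$. Hence
$$
(W_+-W_-)\phi\;=\;\imath\int_\RM dt\;\tilde f(t)\,e^{\imath tH}\,\Pi^*V\alpha\;=\;2\pi\imath\,f(H)\,\Pi^*V\alpha\;.
$$
This vector is orthogonal to $e^{-\imath tH}\psi$. As $\alpha$ is arbitrary, $\one_OV\Pi e^{-\imath tH}f(H)\psi=0$ for all $t$. The multiplier $\one_O$ commutes with $H_0$, so $\one_Oe^{\imath tH_0}e^{-\imath tH}f(H)\psi$ does not depend on $t$. Its weak limit as $t\to\infty$ is $\one_OW_+^*f(H)\psi=0$. Therefore
\begin{equation}
\label{eq-dark}
\one_O\,f(H)\,\psi\;=\;0\;.
\end{equation}

Let $\mu$ be the spectral measure of $\psi$. Define $\psi_E(n,x)$ by
$$
\bigl(f(H)\psi\bigr)(n,x)\;=\;\int\mu(dE)\,f(E)\,\psi_E(n,x)\qquad\mbox{for all bounded Borel $f$.}
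$$
Then $\int\mu(dE)\,|\psi_E(n,x)|^2\leq1$ at each site. So for $\mu$-almost every $E$, the function $\psi_E$ is polynomially bounded and solves $H\psi_E=E\psi_E$. Countably many products $I\times O$ cover the set $\{|E-\Ee(k)|<b\}$. Testing \eqref{eq-dark} against a countable dense family of $\hat\alpha\in C_c^\infty(O)$ shows that $\psi_E$ does not radiate, again for $\mu$-almost every $E$. By (i), $\psi_E$ then vanishes on $\Lambda$. Thus $\Pi e^{-\imath tH}\psi=0$ for all $t$. It follows that $e^{\imath tH_0}e^{-\imath tH}\psi$ is constant in $t$, and $\psi=W_+^*\psi=0$.

\vspace{.2cm}

(iii) By (ii), it suffices to show that $W_+W_+^*=W_-W_-^*$. We use the Kato-Rosenblum theorem of Li, Shen, Shi and Wang \cite{LSSW}, which reads as follows. Let $\Mm$ be a countably decomposable, properly infinite von Neumann algebra with a faithful normal semifinite trace. For self-adjoint $H\in\Mm$, let $P^\infty_{ac}(H)$ be the supremum of the projections $\pi\in\Mm$ for which $E\mapsto\pi\one_{(-\infty,E]}(H)\pi$ is absolutely continuous in norm. If $H,H_0\in\Mm$ are self-adjoint and $|H-H_0|$ has finite trace, then
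$$
W\;=\;\mbox{s-}\lim_{t\to\infty}e^{\imath tH}e^{-\imath tH_0}P^\infty_{ac}(H_0)\quad\mbox{exists, and}\quad WW^*\;=\;P^\infty_{ac}(H)\;.
$$

Let $\Omega=[-K,K]^{\ZM^d}$ carry the law of $V$. Take for $\Mm$ the algebra of bounded covariant operator families, that is, $(L^\infty(\Omega)\rtimes\ZM^d)\,\overline\otimes\,{\cal B}(\ell^2(\LM))$ acting on $L^2(\Omega;\ell^2(\ZM^d\times\LM))$. Its trace is $\Tt\otimes{\rm Tr}$, and $|H-H_0|$ has trace at most $K$. If a unit vector $\phi\in\ell^2(\LM)$ has a bounded spectral density for $h$, then $\pi=\one\otimes|\phi\rangle\langle\phi|$ makes $E\mapsto\pi\one_{(-\infty,E]}(H_0)\pi$ Lipschitz in norm. Such vectors are total, so $P^\infty_{ac}(H_0)=\one$. The theorem gives $W_+W_+^*=P^\infty_{ac}(H)$ almost surely. Applied to $-H$ and $-H_0$, it gives $W_-W_-^*=P^\infty_{ac}(-H)=P^\infty_{ac}(H)$. \qed

\end{document}
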